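\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cV}{\mathcal V}

\title[Eigenvalues of K\"ahler manifolds of large genus]{Eigenvalues of the Laplacian on algebraic K\"ahler manifolds of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex projective manifold of dimension $n$ and geometric genus $p_g$. We prove that the Laplace eigenvalues of any K\"ahler metric on $X$, in any K\"ahler class, satisfy
\[
\lambda_j\le \Big(\frac{n}{4(n+1)}+\varepsilon\Big)\,\kappa
\qquad\text{for } 1\le j\le c(n,\varepsilon)\,p_g ,
\]
where $-\kappa$ is the mean value of the scalar curvature. No pointwise curvature bound and no condition on the fundamental group is assumed. The constant $n/(4(n+1))$ is that of the complex hyperbolic space, and it is optimal in every dimension.
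\end{abstract}

\maketitle

\section{Introduction}

Consider a connected complex projective manifold $X$ of dimension $n$ with a K\"ahler metric $\omega$, and write
\[
0=\lambda_0(\omega)<\lambda_1(\omega)\le\lambda_2(\omega)\le\cdots
\]
for the eigenvalues of its Laplacian on functions. We denote by $\mu$ the Riemannian measure divided by the volume, by $S$ the scalar curvature, by $K_X$ the canonical bundle and by $p_g=h^0(K_X)$ the geometric genus. The \emph{normalized degree} of a line bundle $L$ is
\[
d(L)=4\pi n\,\frac{c_1(L)\cdot[\omega]^{n-1}}{[\omega]^n},
\qquad\text{and we put}\qquad
\kappa=d(K_X)=-\int_X S\,d\mu .
\]
The quotients $\lambda_j/\kappa$ do not change when the metric is rescaled.

On a surface of genus $g$ every metric is K\"ahler and $\kappa=8\pi(g-1)/Area$. Bounding $\lambda_1/\kappa$ is then the classical problem of bounding $\lambda_1 Area$ in terms of the genus. As $g\to\infty$, Yang and Yau \cite{yy} obtained $\lambda_1Area\le(4+o(1))\pi g$. The factor $4$ was lowered to $3.416$ by Karpukhin and Vinokurov \cite{kv} and to $4(3-\sqrt5)\approx3.056$ by Ros \cite{ros}. The hyperbolic surfaces of Hide and Magee \cite{hm} show that it cannot go below $1$.

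In higher dimension the basic estimate is due to Bourguignon, Li and Yau \cite{bly}: a full holomorphic immersion in $\mathbb{CP}^{N}$ with hyperplane bundle $L$ gives $\lambda_1\le\frac{N+1}{N}d(L)$. It was extended to maps into Grassmannians and other Hermitian symmetric spaces by Arezzo, Ghigi and Loi \cite{agl} and Biliotti and Ghigi \cite{bg}, and to higher eigenvalues by Kokarev \cite{kok}. For a canonically embedded manifold of large genus it says that $\lambda_1\le(1+o(1))\kappa$.

The model space suggests a much smaller constant. The complex hyperbolic space of holomorphic curvature $-4$ has $S=-4n(n+1)$, and its spectrum starts at $n^2$. Li and Wang \cite{lw} and Munteanu \cite{mun} proved that it has the largest bottom of the spectrum among complete K\"ahler manifolds with the same pointwise lower bound on the bisectional or the Ricci curvature.

We show that the constant of the model holds for all K\"ahler metrics as soon as the genus is large, and for a number of eigenvalues proportional to the genus. The following statement is contained in Theorems \ref{genus} and \ref{sharp}.

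\begin{quote}\itshape
Given $n\ge1$ and $\varepsilon>0$ there is $c>0$ such that every K\"ahler metric on every projective manifold of dimension $n$ satisfies
\[
\lambda_j\le\Big(\frac{n}{4(n+1)}+\varepsilon\Big)\kappa,\qquad 1\le j\le c\,p_g .
\]
In no dimension can $\frac{n}{4(n+1)}$ be replaced by a smaller number.
\end{quote}

This is a K\"ahler counterpart of Serre's form \cite{serre} of the Alon--Boppana theorem for regular graphs. Unlike regular graphs, our manifolds have no local model: the metric is arbitrary, and $X$ may be simply connected.

When $K_X$ is nef, the genus can be replaced by $K_X^n$. Hence only finitely many deformation types of manifolds with ample canonical bundle carry a K\"ahler metric with $\lambda_1>(\frac{n}{4(n+1)}+\varepsilon)\kappa$, see Corollary \ref{finite}. Both results come from an inequality for arbitrary line bundles, Theorem \ref{main}.

For $n=1$ the statement replaces the factor $3.056$ above by $1$. In that dimension we also prove a finer bound for special linear series, Theorem \ref{curves}, and deduce a lower bound for the degrees of projective models of modular curves.

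Two points are left open. We do not estimate $c(n,\varepsilon)$. And optimality refers to the statement as displayed; for $n\ge2$ we do not decide whether the single eigenvalue $\lambda_1$ obeys a better asymptotic bound.

Our test functions extend those of Ros \cite{ros3,ros} and Karpukhin and Vinokurov \cite{kv}. In those papers a point of a projective curve is sent to a Hermitian matrix built from the point and its tangent line. We use the osculating spaces of all orders $k\le r$, each with a weight $c_k$. The energy of the resulting map is a quadratic form in the differences $c_k-c_{k+1}$, and the constant $n/(4(n+1))$ comes from Hardy's inequality.

For $n\ge2$ there are two difficulties which do not appear for curves. First, the osculating spaces may have less than the expected dimension, and then the Pl\"ucker formulas are not available. We replace them by an inequality, Proposition \ref{plucker}, which rests on a positivity theorem of Campana and P\u aun \cite{cp}. Second, it may be impossible to move the center of mass to a multiple of the identity. We show in Proposition \ref{center} that this can always be done for a suitable linear subsystem. Since the matrices involved are positive semidefinite, the same normalization then controls many eigenvalues at once.

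\section{Preliminaries}

\subsection{Osculating flags}\label{flags}

Let $L$ be a line bundle on $X$ and $V\subset H^0(X,L)$ a nonzero subspace. For $x\in X$ and $k\ge-1$, let $\cV_k(x)$ be the space of sections in $V$ which vanish at $x$ to order at least $k+1$. Thus
\[
V=\cV_{-1}(x)\supset\cV_0(x)\supset\cV_1(x)\supset\cdots .
\]
Let $M_k$ be the largest value of the codimension of $\cV_k(x)$, and put
\begin{equation}\label{NMR}
N_k=M_k-M_{k-1},\qquad R_k=M_0+\cdots+M_{k-1},
\end{equation}
with $M_{-1}=R_0=0$. We have $M_k\le\binom{n+k}{n}$, and $M_k=\dim V$ for large $k$. On a dense Zariski open set $X^\circ$ all these largest values are attained, and there the $\cV_k$ are holomorphic subbundles of the trivial bundle $V$.

For $x\in X^\circ$, the Taylor term of degree $k$ gives an injection
\begin{equation}\label{taylor}
\cV_{k-1}(x)/\cV_k(x)\longrightarrow \Sym^kT_x^*X\otimes L_x .
\end{equation}
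After choosing coordinates and a frame of $L$, its image is a space $G_k(x)$ of homogeneous polynomials of degree $k$, with $\dim G_k(x)=N_k$. These spaces are the fundamental forms of projective differential geometry. The next property is classical, see \cite{gh}.

\begin{lemma}\label{deriv}
Let $k\ge1$. On $X^\circ$, the derivatives of a holomorphic section of $\cV_{k-1}$ lie in $\cV_{k-2}$. Moreover, the partial derivatives of a polynomial in $G_k(x)$ lie in $G_{k-1}(x)$.
\end{lemma}

\begin{proof}
A local holomorphic section $z\mapsto s_z$ of $\cV_{k-1}$ has an expansion
\[
s_z(w)=\sum_{|\alpha|\ge k}a_\alpha(z)(w-z)^\alpha .
\]
So $\partial s_z/\partial z_i\in V$ vanishes at $z$ to order at least $k-1$. If $q$ is the term of degree $k$ of $s_z$, the term of degree $k-1$ of $\partial s_z/\partial z_i$ is $-\partial_iq$. Every element of $\cV_{k-1}(x)$ extends to such a section.
\end{proof}

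We call a set $D\subset\mathbb Z_{\ge0}^n$ a \emph{staircase} if $\alpha\in D$ and $0\le\beta\le\alpha$, coordinatewise, imply $\beta\in D$. Fix $x\in X^\circ$ and let $D$ consist of the exponents of the lexicographic leading monomials of the nonzero elements of all the $G_k(x)$. If $q$ has leading exponent $\alpha$ and $\alpha_i\ge1$, then $\partial_iq$ has leading exponent $\alpha-e_i$. By Lemma \ref{deriv}, $D$ is a staircase. It has exactly $N_k$ elements of degree $|\alpha|=k$, and we call it a staircase of $V$.

Now choose a Hermitian product on $V$, and give the real vector space of self-adjoint endomorphisms the Euclidean product $\tr(AB)$. Let $P_k(x)$ be the orthogonal projection onto $\cV_k(x)^\perp$, with $P_{-1}=0$. Then $P_k-P_{k-1}$ projects onto the space $W_k=\cV_{k-1}\cap\cV_k^\perp$, of dimension $N_k$. Given real numbers $c_0,\dots,c_r$ and $c_{r+1}=0$, we define on $X^\circ$ the map
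\begin{equation}\label{Phi}
\Phi=\sum_{k=0}^rc_k(P_k-P_{k-1})=\sum_{k=0}^r(c_k-c_{k+1})P_k .
\end{equation}
For $n=r=1$ and $(c_0,c_1)=(1-a,a)$ this is the map $\phi_a$ of \cite{ros}.

\begin{lemma}\label{norms}
On $X^\circ$ we have
\[
|\Phi|^2=\sum_{k=0}^rN_kc_k^2,\qquad
|\nabla\Phi|^2=\sum_{k=0}^r(c_k-c_{k+1})^2|\nabla P_k|^2 .
\]
\end{lemma}

\begin{proof}
The first identity is clear. For a real tangent vector $v$, let $B_k(v):\cV_k\to\cV_k^\perp$ be the second fundamental form, $s\mapsto P_k(\partial_vs)$, extended by zero on $\cV_k^\perp$. Then $dP_k(v)=-B_k(v)-B_k(v)^*$. By Lemma \ref{deriv}, $B_k(v)$ takes values in $W_k$ and vanishes on $\cV_{k+1}$. So in the decomposition $V=\bigoplus W_i$ the only nonzero blocks of $dP_k(v)$ are $(k,k+1)$ and $(k+1,k)$. Hence the endomorphisms $dP_k(v)$ are mutually orthogonal.
\end{proof}

\subsection{A Pl\"ucker inequality}

The canonical bundle of a projective manifold is pseudo-effective if and only if the manifold is not uniruled \cite{bdpp}. This holds in particular if $p_g\ge1$ or if $K_X$ is nef. We will use the following result.

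\begin{theorem}[Campana and P\u aun \cite{cp}]\label{CP}
Let $Y$ be a projective manifold with $K_Y$ pseudo-effective. Then every torsion-free coherent quotient of a tensor power of $\Omega^1_Y$ has pseudo-effective determinant.
\end{theorem}

In particular, a line bundle on $Y$ which receives a nonzero morphism from a tensor power of $\Omega^1_Y$ is pseudo-effective, since it differs from the determinant of the image by an effective divisor.

\begin{proposition}\label{plucker}
If $X$ is not uniruled, then for every Hermitian product on $V$ and every $k\ge0$,
\[
\int_{X^\circ}|\nabla P_k|^2\,d\mu\le M_k\,d(L)+R_k\,\kappa .
\]
\end{proposition}

\begin{proof}
The flag $(\cV_k)$ defines a rational map from $X$ to a flag manifold. Resolve it by a birational morphism $\nu:Y\to X$, with $Y$ smooth and projective, which is an isomorphism over $X^\circ$. The $\cV_k$ extend to subbundles of the trivial bundle $V$ over $Y$. For a vector bundle $E$ on $Y$ write
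\[
d(E)=4\pi n\,c_1(E)\cdot[\nu^*\omega]^{n-1}/[\omega]^n .
\]
This number is nonnegative for pseudo-effective line bundles. As $K_Y-\nu^*K_X$ is effective and exceptional, $K_Y$ is pseudo-effective and $d(K_Y)=\kappa$. We write $L$ also for $\nu^*L$.

Near $x\in X^\circ$, the bundle $\cV_k$ is the graph of a holomorphic family of linear maps $Z:\cV_k(x)\to\cV_k(x)^\perp$ with $Z(x)=0$. The forms $i\partial\bar\partial\log\det(I+Z^*Z)$ are the local expressions of a smooth form $\theta$ on $Y$ which represents $2\pi c_1(V/\cV_k)$. At $x$ we have $|dP_k(v)|^2=2|dZ(v)|^2=\theta(v,Jv)$. Therefore $|\nabla P_k|^2\omega^n=2n\,\theta\wedge\omega^{n-1}$, and
\[
\int_{X^\circ}|\nabla P_k|^2d\mu=d(V/\cV_k)=\sum_{i=0}^kd(Q_i),\qquad Q_i=\cV_{i-1}/\cV_i .
\]
By (\ref{NMR}), it is enough to prove that for each $k$ the line bundle
\begin{equation}\label{psef}
K_Y^{\,m}\otimes L^{N_k}\otimes(\det Q_k)^{-1},\qquad m=M_{k-1},
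\end{equation}
is pseudo-effective. We may assume $N_k\ge1$.

For every $y\in Y$, an element of $\cV_{k-1}(y)$ pulls back to a section on $Y$ which vanishes at $y$ to order at least $k$. Indeed, this is a closed condition and it holds over $X^\circ$. Thus (\ref{taylor}) extends to a morphism $Q_k\to\Sym^k\Omega^1_Y\otimes L$, which is injective over $X^\circ$. Its top exterior power is a nonzero morphism
\[
\det Q_k\otimes L^{-N_k}\longrightarrow\Lambda^{N_k}\Sym^k\Omega^1_Y .
\]
Decompose the representation $\Lambda^{N_k}\Sym^k\mathbb C^n$ of $GL(n,\mathbb C)$ into irreducible ones. They are Schur modules $\mathbb S_\tau\mathbb C^n$, with highest weights $\tau_1\ge\dots\ge\tau_n\ge0$, see \cite{fh}. Choose a summand for which the component
\begin{equation}\label{component}
\det Q_k\otimes L^{-N_k}\longrightarrow\mathbb S_\tau\Omega^1_Y
\end{equation}
is nonzero at some point $x\in X^\circ$.

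\emph{We claim that $\tau_1\le m$.} Let $\xi$ be a generator of $\Lambda^{N_k}G_k(x)$, and take any basis $z_1,\dots,z_n$ of $T_x^*X$. Choose a basis of $G_k(x)$ adapted to the filtration by the degree in $z_1$. The number of its elements of degree at least $i$ in $z_1$ is the rank of $\partial_1^{\,i}$ on $G_k(x)$. By Lemma \ref{deriv} this rank is at most $N_{k-i}$. So the degrees in $z_1$ of the elements of the basis add up to at most
\[
N_{k-1}+\dots+N_0=m .
\]
Hence every weight occurring in $\xi$ has first coordinate at most $m$. The basis $z_1,\dots,z_n$ was arbitrary, so the same is true of all the translates of $\xi$ under $GL(n,\mathbb C)$, and of their projections to the chosen summand. These projections span the summand, because it is irreducible. Since $\tau$ is one of its weights, the claim follows.

Consequently $\tau'=(m-\tau_n,\dots,m-\tau_1)$ is a partition, and
\[
(\mathbb S_\tau\Omega_Y^1)^*\otimes K_Y^{\,m}\cong\mathbb S_{\tau'}\Omega^1_Y
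\]
is a direct summand of $(\Omega_Y^1)^{\otimes|\tau'|}$. Dualizing (\ref{component}) and twisting by $K_Y^{\,m}$, we get a nonzero morphism from this tensor power to the line bundle (\ref{psef}). If $|\tau'|=0$ the morphism is a section. Otherwise Theorem \ref{CP} applies. In both cases (\ref{psef}) is pseudo-effective.
\end{proof}

For a curve of genus $g$ this is the familiar bound $(k+1)(\deg L+k(g-1))$ for the degree of the $k$-th associated curve.

\subsection{A Hardy inequality for staircases}

For an arbitrary staircase $D$, let $N_k$ be the number of its elements of degree $k$, and define $M_k$ and $R_k$ by (\ref{NMR}). By a \emph{weight of length $r$} we mean numbers $c_0,\dots,c_r\ge0$ with $\sum N_kc_k^2=1$. We put $c_k=0$ for $k>r$.

\begin{lemma}\label{hardy}
Given $n\ge1$ and $\varepsilon>0$ there is $r\ge1$ with the following property. Every staircase in $\mathbb Z_{\ge0}^n$ containing an element of degree $r$ has a weight of length $r$ such that
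\[
\sum_k(c_k-c_{k+1})^2R_k<\frac{n}{4(n+1)}+\varepsilon,\qquad
\sum_k(c_k-c_{k+1})^2M_k<\varepsilon .
\]
\end{lemma}

\begin{proof}
We first find such a weight, of some finite length, for a fixed infinite staircase $D$. The monomials with exponent outside $D$ span an ideal. By Hilbert's theorem, $N_k$ agrees for large $k$ with a polynomial. This polynomial is nonzero and has degree $p-1$ for some $1\le p\le n$. So for some $a>0$,
\[
N_k\sim ap\,k^{p-1},\qquad M_k\sim a\,k^p,\qquad R_k\sim\frac{a}{p+1}k^{p+1}.
\]
Take a nonzero function $\chi\ge0$ in $C_c^\infty(\mathbb R)$. Put $u(t)=t^{-p/2}\chi(\log t)$, $u(0)=0$, and $c_k=u(k/T)$. As $T\to\infty$, Riemann sums give
\begin{align*}
T^{-p}\sum N_kc_k^2&\longrightarrow ap\int_0^\infty t^{p-1}u^2\,dt=ap\int_{\mathbb R}\chi^2,\\
T^{-p}\sum(c_k-c_{k+1})^2R_k&\longrightarrow\frac{a}{p+1}\int_0^\infty t^{p+1}u'^2\,dt
=\frac a{p+1}\int_{\mathbb R}\Big(\chi'^2+\frac{p^2}4\chi^2\Big),\\
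T^{-p}\sum(c_k-c_{k+1})^2M_k&\longrightarrow0 .
\end{align*}
We can make $\int\chi'^2/\int\chi^2$ arbitrarily small. The quotient of the second limit by the first is then arbitrarily close to $\frac p{4(p+1)}\le\frac n{4(n+1)}$. Taking $T$ large and normalizing, we obtain the weight.

Suppose now that for each $r$ some staircase $D_r$ violates the lemma. Along a subsequence, the characteristic functions of the $D_r$ converge pointwise to that of a staircase $D$. It has elements of every degree, so it admits a weight as above, of some length $r_0$. For large $r$ in the subsequence, $D_r$ and $D$ agree in degrees at most $r_0$. The same weight, extended by zeros, then works for $D_r$. This is a contradiction.
\end{proof}

\section{The center of mass}

In this section we fix $r\ge1$ and put $b=\binom{n+r}{n}$. For a subspace $U\subset H^0(X,L)$, let $m(U)\le b$ be the rank, at a general point, of the map which sends a section in $U$ to its $r$-jet. The existence of the Hermitian product in the next statement is an instance of the Kempf--Ness principle; compare Wang \cite{wang} and \cite{agl,bg}. We include a proof.

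\begin{proposition}\label{center}
Assume $h^0(L)>0$. There are a nonzero subspace $V\subset H^0(X,L)$ and a Hermitian product on $V$ such that
\[
\int_{X^\circ}P_r\,d\mu=\eta\,I,\qquad\text{where}\quad
\eta=\frac{M_r}{\dim V}\le\frac{b}{h^0(L)} .
\]
\end{proposition}

\begin{proof}
Let $\eta$ be the least value of $m(U)/\dim U$ over all nonzero subspaces, and let $V$ have the least dimension among those which attain it. Then $\eta\le b/h^0(L)$ and
\begin{equation}\label{stable}
m(U)>\eta\dim U\qquad\text{whenever } 0\ne U\subsetneq V .
\end{equation}
Put $N=\dim V$ and fix a Hermitian product $h_0$ on $V$. For $x\in X^\circ$, let $w(x)\in\Lambda^{M_r}V^*$ be a Pl\"ucker vector of the annihilator of $\cV_r(x)$, of unit length for $h_0$. For any Hermitian product $h$ define
\[
F(h)=-\int_{X^\circ}\log|w(x)|_h^2\,d\mu(x)-\eta\log\det(h/h_0).
\]
The integrand and its derivatives in $h$ are bounded in $x$, locally uniformly in $h$. So $F$ is smooth, and it is unchanged when $h$ is rescaled. Its derivative at $h$ along the path $h(e^{tA}\cdot,\cdot)$, with $A$ self-adjoint for $h$, is
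\[
\int_{X^\circ}\tr(AP_r)\,d\mu-\eta\tr A .
\]
It is therefore enough to show that $F$ attains a maximum.

Let $A\neq0$ be trace-free and self-adjoint for $h_0$, with eigenvalues $a_1\le\dots\le a_N$ and orthonormal eigenvectors $e_1,\dots,e_N$. Let $w_I(x)$ be the coordinates of $w(x)$ in the associated basis, and put $a_I=\sum_{i\in I}a_i$. Then
\[
f_A(t):=F\big(h_0(e^{tA}\cdot,\cdot)\big)=-\int_{X^\circ}\log\Big(\sum_I|w_I(x)|^2e^{-ta_I}\Big)d\mu(x)
\]
is concave in $t$, and $f_A(0)=0$. By dominated convergence,
\[
\lim_{t\to\infty}\frac{f_A(t)}t=\int_{X^\circ}\min\{a_I: w_I(x)\ne0\}\,d\mu(x).
\]
Let $U_i$ be the span of $e_1,\dots,e_i$ and $m_i=m(U_i)$, with $m_0=0$. For $x$ outside a proper analytic subset, the image of $U_i$ in $V/\cV_r(x)$ has dimension $m_i$ for all $i$. For such $x$, the set $I=\{i:m_i>m_{i-1}\}$ has $w_I(x)\ne0$. Since $\tr A=0$ and $m_N=\eta N$, the limit is at most
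\[
\sum_{i=1}^Na_i(m_i-m_{i-1}-\eta)=-\sum_{i=1}^{N-1}(a_{i+1}-a_i)(m_i-\eta i),
\]
and this is negative by (\ref{stable}).

Thus $f_A(t_0)<0$ for some $t_0>0$. By continuity and concavity, $f_{A'}(t)<0$ for all $A'$ near $A$ and all $t\ge t_0$. The unit sphere of trace-free self-adjoint endomorphisms is compact. Hence the set of products $h$ with $\det(h/h_0)=1$ and $F(h)\ge0$ is compact. It contains $h_0$, so $F$ attains its maximum.
\end{proof}

The center of mass of $\Phi$ need not be a multiple of the identity. What we use instead is that $\Phi$ is almost orthogonal to every fixed function.

\begin{lemma}\label{schur}
Let $V$ and its Hermitian product be as in Proposition \ref{center}, and suppose $0\le c_k\le1$ for all $k$. Then every real function $\varphi\in L^2(\mu)$ satisfies
\[
\Big|\int_{X^\circ}\varphi\,\Phi\,d\mu\Big|^2\le\frac{b^2}{h^0(L)}\int_X\varphi^2d\mu .
\]
\end{lemma}

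\begin{proof}
We have $0\le\Phi\le P_r$ as self-adjoint endomorphisms. So the symmetric kernel $H(x,y)=\tr(\Phi(x)\Phi(y))$ is nonnegative, and
\[
\int H(x,y)\,d\mu(y)\le\eta\tr\Phi(x)\le\eta M_r\le\frac{b^2}{h^0(L)} .
\]
The left side of the statement equals $\iint\varphi(x)\varphi(y)H(x,y)\,d\mu\,d\mu$. Now use $2\varphi(x)\varphi(y)\le\varphi(x)^2+\varphi(y)^2$.
\end{proof}

\section{Upper bounds for the eigenvalues of the Laplacian}

We begin with the estimate given by an arbitrary weight.

\begin{proposition}\label{estimate}
Suppose that $X$ is not uniruled, $r\ge1$ and $h^0(L)>b=\binom{n+r}n$. Then there is a staircase containing an element of degree $r$ such that, for each of its weights of length $r$ and each $j\ge1$,
\[
\Big(1-\frac{j\,b^2}{h^0(L)}\Big)\lambda_j(\omega)\le\sum_{k=0}^r(c_k-c_{k+1})^2\big(M_k\,d(L)+R_k\,\kappa\big).
\]
\end{proposition}

\begin{proof}
Take $V$ and its Hermitian product from Proposition \ref{center}, and let $D$ be a staircase of $V$. Since $\eta<1$, we have $M_r<\dim V$. So $D$ has an element of degree greater than $r$, and $N_k\ge1$ for all $k\le r$. In particular every weight satisfies $0\le c_k\le1$.

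By Lemma \ref{norms} and Proposition \ref{plucker}, the map (\ref{Phi}) has $|\Phi|=1$, and $\int|\nabla\Phi|^2d\mu$ is at most the right side of the statement. The complement of $X^\circ$ has real codimension at least two, so the components of $\Phi$ belong to $W^{1,2}(X)$.

Let $\varphi_0,\varphi_1,\dots$ be real eigenfunctions forming an orthonormal basis of $L^2(\mu)$. Expanding $\Phi$ in this basis and using Lemma \ref{schur}, we get
\[
\int|\nabla\Phi|^2d\mu\ge\lambda_j\Big(1-\sum_{i=0}^{j-1}\Big|\int\varphi_i\Phi\,d\mu\Big|^2\Big)
\ge\lambda_j\Big(1-\frac{j\,b^2}{h^0(L)}\Big).\qedhere
\]
\end{proof}

\begin{theorem}\label{main}
Given $n\ge1$ and $\varepsilon>0$ there is $c>0$ with the following property. Let $X$ be a projective manifold of dimension $n$ which is not uniruled, $L$ a line bundle and $\omega$ a K\"ahler metric on $X$. Then
\[
\lambda_j(\omega)\le\frac n{4(n+1)}\,\kappa+\varepsilon\big(\kappa+d(L)\big),\qquad1\le j\le c\,h^0(L).
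\]
\end{theorem}

\begin{proof}
We may assume $\varepsilon\le1$. Let $r$ be given by Lemma \ref{hardy} for $\varepsilon/4$, and put $c=\varepsilon/(4b^2)$. If $1\le j\le c\,h^0(L)$, then $h^0(L)>b$. Also $d(L)\ge0$ and $\kappa\ge0$, because $L$ is effective and $K_X$ is pseudo-effective. Proposition \ref{estimate}, with the weight of Lemma \ref{hardy}, gives
\[
\Big(1-\frac\varepsilon4\Big)\lambda_j\le\Big(\frac n{4(n+1)}+\frac\varepsilon4\Big)\kappa+\frac\varepsilon4\,d(L),
\]
and this implies the statement.
\end{proof}

Choosing for $L$ a power of the canonical bundle removes all auxiliary data from the inequality.

\begin{theorem}\label{genus}
Given $n\ge1$ and $\varepsilon>0$ there is $c>0$ such that every K\"ahler metric $\omega$ on a projective manifold $X$ of dimension $n$ satisfies
\[
\lambda_j(\omega)\le\Big(\frac n{4(n+1)}+\varepsilon\Big)\kappa
\]
for $1\le j\le c\,p_g$. If $K_X$ is nef, the inequality also holds for $1\le j\le c\,K_X^n$.
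\end{theorem}

\begin{proof}
If $p_g=0$ the first assertion is empty. Otherwise $X$ is not uniruled, and we apply Theorem \ref{main} with $L=K_X$ and $\varepsilon/2$.

Suppose that $K_X$ is nef and $K_X^n>0$. By the Kawamata--Viehweg vanishing theorem \cite{laz}, $h^0(mK_X)=\chi(mK_X)$ for $m\ge2$. This is a polynomial in $m$ whose $n$-th difference is $K_X^n$. Hence $h^0(mK_X)\ge2^{-n}K_X^n$ for some $2\le m\le n+2$. As $d(mK_X)=m\kappa$, it remains to apply Theorem \ref{main} with $L=mK_X$ and $\varepsilon/(n+3)$.
\end{proof}

\begin{corollary}\label{finite}
Fix $n$ and $\varepsilon>0$.

$(i)$ The $n$-dimensional manifolds with ample canonical bundle which admit a K\"ahler metric with $\lambda_1>(\frac n{4(n+1)}+\varepsilon)\kappa$ belong to finitely many deformation types.

$(ii)$ Let $(X,\omega)$ be projective of dimension $n$ and not uniruled. There is $c>0$ such that, on any connected unramified covering of $X$ of finite degree $m$, every K\"ahler metric in the pullback of the class $[\omega]$ has
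\[
\lambda_j\le\frac n{4(n+1)}\kappa+\varepsilon,\qquad1\le j\le c\,m .
\]
\end{corollary}

\begin{proof}
In $(i)$, Theorem \ref{genus} gives $K_X^n<1/c$. Canonically polarized manifolds with bounded $K_X^n$ form a bounded family, by Koll\'ar and Matsusaka \cite{km}.

For $(ii)$, choose an ample $A$ such that $L=K_X\otimes A$ has a nonzero section. By Kodaira vanishing and Riemann--Roch, the pullback of $L$ has $m\,h^0(L)$ independent sections. The numbers $\kappa$ and $d(L)$ are the same for all the coverings and all the metrics considered, so Theorem \ref{main} applies.
\end{proof}

Next we show that the constant cannot be improved.

\begin{theorem}\label{sharp}
For each $n\ge1$ there are K\"ahler manifolds $(X_i,\omega_i)$ of dimension $n$, with ample canonical bundle and $p_g(X_i)\to\infty$, such that for every $c>0$
\[
\liminf_{i\to\infty}\frac{\lambda_{j_i}(\omega_i)}{\kappa(\omega_i)}\ge\frac n{4(n+1)},
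\qquad j_i=\lfloor c\,p_g(X_i)\rfloor .
\]
The same holds with $j_i=\lfloor c\,K_{X_i}^n\rfloor$.
\end{theorem}

\begin{proof}
Let $X$ be a compact complex hyperbolic manifold of holomorphic curvature $-4$. Its fundamental group is residually finite. So there is a tower of normal coverings $X_i\to X$, of degrees $m_i\to\infty$, whose groups have trivial intersection. With the lifted metrics $\kappa=4n(n+1)$, and $K_{X_i}^n=m_iK_X^n$.

The $L^2$-cohomology of the complex hyperbolic space is concentrated in degree $n$ \cite{borel}. By L\"uck's approximation theorem \cite{luck}, $h^{n,q}(X_i)\le b_{n+q}(X_i)=o(m_i)$ for $q\ge1$. Together with Hirzebruch proportionality this gives
\[
p_g(X_i)=m_i\,\chi(K_X)+o(m_i),\qquad\chi(K_X)=\frac{K_X^n}{(n+1)^n}>0 .
\]
Thus in both cases $j_i/m_i$ has a positive limit.

On the other hand, the spectrum of the universal covering is $[n^2,\infty)$. By the limit multiplicity theorem for towers \cite{dgw,don}, for each $t<n^2$ the manifold $X_i$ has $o(m_i)$ eigenvalues in $[0,t]$. So $\lambda_{j_i}>t$ for large $i$. Since $n^2/\kappa=\frac n{4(n+1)}$, the theorem follows.
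\end{proof}

We end by returning to surfaces. For $n=1$, Theorem \ref{genus} says that $\lambda_jArea\le(1+8\varepsilon)\pi(g-1)$ for $j\le cg$. If the conformal structure has a large linear series of degree less than $(g-1)/2$, a different weight does better.

\begin{theorem}\label{curves}
Given $\varepsilon>0$ there is $c>0$ with the following property. Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$, and $L$ a line bundle of degree $\delta(g-1)$ with $0\le\delta\le1/2$. Then every conformal metric satisfies
\[
\lambda_j\,Area\le4\pi(g-1)\big(\delta(1-\delta)+\varepsilon\big),\qquad1\le j\le c\,h^0(L).
\]
\end{theorem}

\begin{proof}
In Proposition \ref{estimate} we now have $N_k=1$, $M_k=k+1$ and $R_k=k(k+1)/2$ for $k\le r$. Its right side is $4\pi(g-1)E_\delta/Area$, where
\[
E_\delta=\sum_k(k+1)(k+\delta)(c_k-c_{k+1})^2 .
\]
We claim that for each $\delta$ some weight of finite length has $E_\delta<\delta(1-\delta)+\varepsilon/2$. For $\delta=0$ take $c_0=1$. For $\delta=1/2$ use Lemma \ref{hardy}.

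For $0<\delta<1/2$, define $c_0=1$ and $c_{k+1}=\frac{k+\delta}{k+1}c_k$. Then $c_k=O(k^{\delta-1})$ and $c_k-c_{k+1}=O(k^{\delta-2})$. The numbers
\[
f_k=(k+1)(k+\delta)(c_k-c_{k+1})=(1-\delta)(k+\delta)c_k,\qquad f_{-1}=0,
\]
satisfy $f_k-f_{k-1}=\delta(1-\delta)c_k$ and $f_kc_k\to0$. Summation by parts gives $E_\delta=\delta(1-\delta)\sum c_k^2<\infty$. Multiply $c_k$ by $\psi(k/T)$, where $\psi\ge0$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. This changes both $E_\delta$ and $\sum c_k^2$ by $O(T^{2\delta-1})$, and the claim follows after normalizing.

For a fixed weight, the inequality of the claim is an open condition on $\delta$. So finitely many weights, of a common length $r$, serve for all $\delta\in[0,1/2]$. Proposition \ref{estimate} now gives the theorem, with $c$ small in terms of $\varepsilon$ and $r$.
\end{proof}

For $n=j=1$ our arguments use only two properties of the metric. One is that its measure is finite and has no atoms. The other is the Poincar\'e inequality for smooth functions on $\Sigma$. So Theorem \ref{curves} applies to the hyperbolic metric of a congruence modular curve, whose area is at least $4\pi(g-1)$. This is the way in which Abramovich \cite{abr} bounded the gonality of these curves. By Kim and Sarnak \cite{ks}, here $\lambda_1\ge\frac{975}{4096}=\frac{25}{64}(1-\frac{25}{64})$. As $\delta(1-\delta)$ is strictly increasing on $[0,1/2]$, we obtain the following.

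\begin{corollary}
For each $\varepsilon>0$ there is $N$ such that, on any congruence modular curve of genus $g\ge2$, every line bundle with $h^0(L)\ge N$ has
\[
\deg L\ge\Big(\frac{25}{64}-\varepsilon\Big)(g-1).
\]
For curves which satisfy Selberg's bound $\lambda_1\ge1/4$, the fraction $25/64$ can be replaced by $1/2$.
\end{corollary}

Under the same two hypotheses, the inequality of \cite{bly} gives the fractions $975/4096$ and $1/4$. The value $1/2$ cannot be increased. Indeed, for a prime $p\ge7$, Klein's model of $X(p)$ by theta constants spans $\mathbb{CP}^{(p-3)/2}$ and has degree $(p-3)(p^2-1)/48$, see \cite{ar}, while $g-1=(p-6)(p^2-1)/24$.

\end{document}
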